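\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate,1]{label=(\alph*)}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\nc}{\newcommand}
\nc{\Uq}{U_q(\widehat{\mathfrak g})}
\nc{\Uk}{U_q(\mathfrak k)}
\nc{\C}{\mathbb C}\nc{\Z}{\mathbb Z}\nc{\Q}{\mathbb Q}
\nc{\cA}{\mathcal A}\nc{\cD}{\mathcal D}\nc{\cE}{\mathcal E}
\nc{\cF}{\mathcal F}\nc{\cH}{\mathcal H}\nc{\cK}{\mathcal K}
\nc{\cP}{\mathcal P}\nc{\cS}{\mathcal S}
\nc{\bK}{\mathbf K}\nc{\bR}{\mathbf R}\nc{\ft}{\mathfrak t}
\nc{\la}{\lambda}\nc{\La}{\Lambda}\nc{\si}{\sigma}\nc{\ve}{\varepsilon}
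\nc{\ten}{\otimes}\nc{\ol}{\overline}\nc{\wh}{\widehat}
\nc{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\dist}{dist}

\title[Half-infinite chains with trigonometric K-matrices]{Boundary states and the spectrum of half-infinite spin chains with trigonometric K-matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Uk\subset\Uq$ be a $*$-invariant quantum affine symmetric pair with $q>1$, and $V$ a perfect module of level $\ell$ on which it has a trigonometric K-matrix. We prove that the associated half-infinite open spin chain has a gapped ground state of finite multiplicity in the integrable highest weight modules of level $\ell$. Every point in the spectrum of its transfer matrix is a bound state eigenvalue times an elliptic function. The highest weight modules are direct integrals of finite-dimensional $\Uk$-modules on which the transfer matrix acts by scalars. These properties were predicted for the XXZ chain by the vertex operator method. We obtain them in all untwisted affine types.
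\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
A solution of the reflection equation allows one to cut an integrable spin chain without destroying its integrability \cite{Skl88}. Let $\bR(z)\in\End(V\ten V)$ be an R-matrix in braid form and $\bK(z)\in\End(V)$ a K-matrix, both equal to the identity at $z=1$. The half-infinite chain $V\ten V\ten\cdots$ has the formal Hamiltonian
\begin{equation}\label{eq:ham}
h_0+\sum_{x\geq1}h_x,\qquad h_0=-\tfrac12\bK'(1)_1,\qquad h_x=\bR'(1)_{x,x+1}.
\end{equation}
Appel and Vlaar \cite{AV} proved that every affine quantum symmetric pair (QSP) subalgebra $\Uk\subset\Uq$ yields trigonometric K-matrices on irreducible modules. This provides Hamiltonians \eqref{eq:ham} in all types, with commuting transfer matrices \cite{AV24}. The present paper is about their spectrum.

\subsection{}
The expected answer comes from the vertex operator method \cite{DFJMN93,IIJMNT93}. For the XXZ chain with a diagonal K-matrix, Jimbo, Kedem, Kojima, Konno and Miwa \cite{JKKKM95} proposed that the space of states is the sum of the level one highest weight modules, and that the transfer matrix is
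\begin{equation}\label{eq:T}
T(z)=\Phi(z^{-1})^{-1}\,(\bK(z)\ten1)\,\Phi(z),
\end{equation}
where $\Phi(z)$ is a vertex operator. Using free fields they found formal solutions of
\begin{equation}\label{eq:bs}
(\bK(z)\ten1)\,\Phi(z)\,\psi=\La(z)\,\Phi(z^{-1})\,\psi,
\end{equation}
called \emph{boundary states}. They argued that one of these is the ground state, and that the rest of the spectrum arises by adding particles, each of which multiplies $\La(z)$ by an elliptic function.

Formal solutions were later found for diagonal K-matrices in type $\mathsf A$ \cite{FK00} and for triangular ones in type $\mathsf A_1$ \cite{BB13,BK14}. Baseilhac and Belliard \cite{BB13} identified the symmetry of the XXZ chain with a QSP subalgebra. These works take for granted that the method finds the true ground state and misses no part of the spectrum. The spectral results on vertex operators in \cite{Eti94} concern formal power series in $q$, and the study of non-diagonal boundaries in higher rank uses root densities, see \emph{e.g.}\ \cite{JLQCY26}.

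\subsection{}\label{ss:setting}
We work with real $q>1$ and the compact $*$-structure on $\Uq$. In the conventions of \cite{AV}, this is the massive antiferromagnetic regime. We fix the following data:
\begin{itemize}
\item a QSP subalgebra $\Uk$ with generalized Satake diagram $(X,\tau)$, such that $\Uk^*=\Uk$;
\item a perfect module $V$ of level $\ell$ which is $\tau$-symmetric (Definition~\ref{def:perfect}).
\end{itemize}
The symmetry condition ensures that the K-matrix solves the standard reflection equation. Such modules exist for every untwisted affine type and every $\tau$. We normalize $\Uk$ and $\bK(z)$ as in Proposition~\ref{prop:K}.

Let $\cH_\la$ be the Hilbert completion of the integrable module $L(\la)$, and set $\cH=\bigoplus_\la\cH_\la$, the sum over dominant weights of level $\ell$. We show that \eqref{eq:T} defines commuting unitary operators on $\cH$ for $|z|=1$. The Hamiltonian $H=-\frac12T(1)^{-1}T'(1)$ is then defined by functional calculus.

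\begin{theoremintro}\label{thm:1}\hfill
\begin{enumerate}
\item The operator $H$ is self-adjoint and bounded below, and it implements the dynamics generated by \eqref{eq:ham}.\footnote{If $\bK(1)\neq1$, then $h_0$ is given by \eqref{eq:h0}.}
\item The bottom $E_0$ of its spectrum is an isolated eigenvalue of finite multiplicity. The essential spectrum lies in $[E_0+m,\infty)$, where $m>0$ depends only on $V$ and $q$. The lowest eigenspace is a finite-dimensional $\Uk$-module spanned by solutions of \eqref{eq:bs}.
\item Every ground state of the half-infinite chain in the $C^*$-algebraic sense is given by a density matrix on $\cH$.
\end{enumerate}
\end{theoremintro}

Part (c) applies to all limits of ground states of finite chains, whatever the boundary condition at the far end.

\subsection{}
The joint spectrum $\Sigma_\la$ of the $T(z)$ on $\cH_\la$ is a set of functions $\La(z)$. We call its isolated points \emph{bound state eigenvalues}.

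\begin{theoremintro}\label{thm:2}
Every $\La\in\Sigma_\la$ has the form
\[
\La(z)=\La_0(z)\,\frac{\ft(z)}{\ft(z^{-1})},\qquad
\ft(z)=c\,z^k\prod_{j=1}^n\frac{\vartheta(z/a_j)}{\vartheta(z\,\ol{a_j})}.
\]
Here $\La_0$ is a bound state eigenvalue in some $\cH_\mu$, $n\geq0$, $1<|a_j|<q$, $\vartheta(z)=(z;q^{-2})_\infty(q^{-2}/z;q^{-2})_\infty$, and $\ft(q^2z)=\ft(z)$.
\end{theoremintro}

\subsection{}
The last result says that boundary states are complete. It is also a branching law for quantum affine symmetric pairs.

\begin{theoremintro}\label{thm:3}
In the spectral decomposition $\cH_\la=\int^\oplus_{\Sigma_\la}\cH_{\la,\La}\,d\La$, almost every fibre is a finite-dimensional unitary $\Uk$-module, and the evaluation map $L(\la)\to\cH_{\la,\La}$ is a surjective intertwiner.
\end{theoremintro}

In particular, the restriction of a level one module to \emph{any} $*$-invariant QSP subalgebra is a direct integral of finite-dimensional modules.

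\subsection{}
The proofs use neither free fields nor the Bethe ansatz. Crossing symmetry and the generic irreducibility theorem of \cite{AV} show that ratios of eigenvalues are elliptic functions. The energy therefore controls a winding number. This number is an integer, which lets us deform it to $q=\infty$, where it becomes an energy function on paths in a perfect crystal. We can then describe what happens when part of a state moves far from the boundary, in the spirit of the HVZ theorem for Schr\"odinger operators. Finally, a Wiener--Hopf factorization bounds the number of solutions of \eqref{eq:bs}.

The method gives no closed formula for the ground state or its energy, and we do not determine which bound state eigenvalues and which $a_j$ occur.

\subsection{Outline}
Section~\ref{s:vo} proves that the vertex operators of a perfect module are unitary. Section~\ref{s:spin} identifies $\cH$ as a representation of the spin algebra. Boundary transfer matrices are studied in Section~\ref{s:T}, and their behaviour far from the boundary in Section~\ref{s:inf}. Theorems~\ref{thm:1}--\ref{thm:3} are proved in Section~\ref{s:main}.

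\section{Perfect modules and their vertex operators}\label{s:vo}

In this section, we fix conventions and turn the formal identities of the vertex operator method into identities between bounded operators.

\subsection{Unitary modules}
Let $\wh{\mathfrak g}$ be an untwisted affine Lie algebra. Write $(\alpha_i,\alpha_i)=2d_i$ with $d_i$ coprime positive integers, so that $(\rho,\alpha_i)=d_i$, and put $q_i=q^{d_i}$ and $\la_i=\ip{\la,\alpha_i^\vee}$. The coproduct and the $*$-structure of $\Uq$ are
\begin{gather*}
\Delta E_i=E_i\ten1+K_i\ten E_i,\qquad \Delta F_i=F_i\ten K_i^{-1}+1\ten F_i,\\
E_i^*=q_iK_iF_i,\qquad F_i^*=q_i K_i^{-1}E_i,\qquad K_h^*=K_h.
\end{gather*}
Crystal bases are taken at $q=\infty$, as in \cite{Lus94}. Thus $\tilde f_i$ acts on the second factor of $b\ten b'$ if $\ve_i(b)<\varphi_i(b')$, and on the first otherwise. We write $s=q^{-1}\in[0,1)$.

The \emph{shift} $W(z)$ of a module $W$ is its pullback by $E_i\mapsto z^{d_i}E_i$, $F_i\mapsto z^{-d_i}F_i$. For finite-dimensional $W$, the grading shifts of \cite{AV} give isomorphic families, up to a change of variable.

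Let $v_\la\in L(\la)$ be a highest weight vector of norm one. Let $D$ act on the weight space $\la-\beta$ by $(\rho,\beta)$. We write $L(\la)_n$ for its eigenspaces and $\wh L(\la)=\prod_nL(\la)_n$. If $\la$ has level $\ell$ and $\xi$ is a weight with classical part $\bar\xi$, then $(\xi,\xi)\leq(\la,\la)$ gives
\begin{equation}\label{eq:parabola}
(\rho,\la-\xi)\ \geq\ \frac{h^\vee}{2\ell}\,|\bar\xi|^2-O(1+|\bar\xi|).
\end{equation}
For extremal weights this is an equality, up to the error term. By \eqref{eq:parabola} and $\mathfrak{sl}_2$-theory, the generators have norm $e^{O(\sqrt n)}$ on $L(\la)_n$. Hence $\cD_\la=\bigcup_{r>1}\Dom(r^D)\subset\cH_\la$ is a unitary module. Also $\dim L(\la)_n=e^{O(\sqrt n)}$.

\subsection{Perfect modules}\label{ss:perfect}
Let $B$ be a perfect crystal of level $\ell$ \cite{KKMMNN92}. Every $\ve(b)$ has level at least $\ell$. For each dominant $\la$ of level $\ell$ there is a unique $b_\la$ with $\varphi(b_\la)=\la$, and $\si\la=\ve(b_\la)$ defines a permutation of these weights. One has $B(\la)\cong B\ten B(\si\la)$. By iteration, $B(\la)$ is the set of \emph{paths} $p=(p_1,p_2,\dots)$ which eventually agree with the \emph{ground path} $g^\la=(b_\la,b_{\si\la},\dots)$. We call $(b_\la,b_{\si\la})$ a \emph{ground pair}.

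\begin{definition}\label{def:perfect}
A finite-dimensional module $V$ over $\Q(q)$ is \emph{perfect} of level $\ell$ if the following hold.
\begin{enumerate}
\item It is good in the sense of \cite{Kas02}, and the roots of its Drinfeld polynomials lie in $\pm q^{\Z}$.
\item Its global basis is orthonormal at $q=\infty$ for a $*$-invariant symmetric form, and spans an irreducible module at every $q>1$.
\item Its crystal $B$ is perfect of level $\ell$, and $\si$ is induced by a diagram automorphism.
\end{enumerate}
It is \emph{$\tau$-symmetric} if, for every $q>1$, its twist $V^{\omega\tau}$ is isomorphic to a shift of $V$. Here $\omega$ is the Chevalley involution $E_i\leftrightarrow-F_i$, $K_h\mapsto K_{-h}$.
\end{definition}

\begin{example}
The symmetric powers of the vector representation in type $\mathsf A$ are perfect. Fundamental modules satisfy (a) and (b) \cite{Kas02,BN04}. They satisfy (c) with $\ell=1$ at the long nodes in classical types \cite{FOS10}, and at the adjoint node in exceptional types \cite{BFKL06}. All these are $\tau$-symmetric when $\tau$ extends the opposition involution \cite[Sec.~7.8]{AV}.

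For any involution $\tau$, let $V$ be one of these fundamental modules and $V'$ its twist by $E_i\leftrightarrow F_{\tau(i)}$. Then $V\ten V'$ is perfect of level one by \cite[Sec.~8]{Kas02} and \cite[Sec.~6]{FM01}. It is $\tau$-symmetric because the twist reverses tensor products.
\end{example}

Fix a perfect module $V$. By irreducibility, the form in (b) is regular and non-degenerate at every $q>1$, hence positive definite. We orthonormalize the global bases of $V$ and $L(\la)$ by the inverse square roots of their Gram matrices. This identifies $V$ with $\C^B$ and $\cH_\la$ with $\ell^2(B(\la))$ for all $s\in[0,1)$.

Put $\ol V=V^\omega$. Up to the signs of $E_i$ and $F_i$, which play no role, it is perfect with permutation $\si^{-1}$. A check on generators shows that linear maps $Y_b:W\to W'$ define an intertwiner $V(z)\ten W\to W'$ if and only if
\begin{equation}\label{eq:dual}
\textstyle\sum_b b\ten Y_b:\ W\to\ol V(qz)\ten W'
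\end{equation}
is an intertwiner.

For a finite-dimensional module $W$ put $W[\mu]=\bigcap_i\ker E_i^{\mu_i+1}$. An intertwiner $L(\la)\to W\ten\wh L(\mu)$ is determined by the coefficient of $v_\mu$ in the image of $v_\la$, and this coefficient lies in $W[\mu]$ \cite{DJO93}. Let $W$ be $V$, $\ol V$, or a tensor product of two such modules with generic shifts. These have global bases \cite[Sec.~8]{Kas02}, and the image of $F_i^{n}$ is spanned by the basis vectors with $\ve_i\geq n$. By duality, $\dim W[\mu]$ is the number of crystal elements with $\ve\leq\mu$. Therefore
\begin{equation}\label{eq:count}
\dim W[\mu]=1\ \text{ if $\mu$ has level $\ell$},\qquad W[\mu]=0\ \text{ if $\mu$ has smaller level}.
\end{equation}
This holds over $\Q(q)$ and at every $q>1$.

\subsection{R-matrices}\label{ss:R}
Let $\cP$ be the group of products $\prod_j(1-\zeta_jq^{-m_j}z)^{\pm1}$ in which the $\zeta_j$ are roots of unity, the $m_j$ are rational with bounded denominators, and $\#\{j:m_j\leq m\}$ is finite and of polynomial growth. Such a product is meromorphic in $z$, both for real $q>1$ and in the $q^{-1}$-adic sense.

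On a product of two fundamental modules, the universal R-matrix and its inverse are each an element of $\cP$ times a matrix of Laurent polynomials in $z$. This follows from the product formula in \cite[App.~A]{AK97} and the location of the poles in \cite[Sec.~6]{FM01}. The property passes to tensor products and subquotients, so it holds for $V$ and $\ol V$.

Let $\bR(z/w):V(z)\ten V(w)\to V(w)\ten V(z)$ be the rational intertwiner which fixes the square of the highest weight vector. It is unitary on $|z/w|=1$, by generic irreducibility and Schur's lemma. We have $\bR(1)=1$, since $V\ten V$ is good and hence irreducible. The poles of $\bR$ are of the form $\zeta q^m$, and unitarity excludes $m=0$. Unitarity also bounds the coefficients of the numerator, which are rational in $s$. Hence $\bR(z)$ is smooth in $(s,z)\in[0,1)\times S^1$.

\subsection{Vertex operators}
By \cite{DJO93}, there is an intertwiner $\Phi:L(\la)\to V\ten\wh L(\si\la)$, unique up to a scalar. It preserves crystal lattices and reduces at $q=\infty$ to $B(\la)\cong B\ten B(\si\la)$. Then $\Phi(z)=(1\ten z^D)\Phi z^{-D}$ is an intertwiner to $V(z)\ten\wh L(\si\la)$. We write
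\[
\Phi(z)=\sum_{b\in B}b\ten\Phi_b(z)=\sum_{k\in\Z}z^k\,\Phi[k].
\]
We denote by $\Phi(z_1,\dots,z_n)$ the composite of $n$ vertex operators whose $j$-th factor is $V(z_j)$. For instance, $\Phi(z,w)=(1\ten\Phi(w))\Phi(z)$.

\begin{theorem}\label{thm:vo}
The vertex operators can be normalized so that the following hold.
\begin{enumerate}
\item $\Phi$ is a unitary operator $\cH_\la\to V\ten\cH_{\si\la}$. It is strongly continuous in $s\in[0,1)$, and is the crystal isomorphism at $s=0$.
\item $\Phi(z)$ is uniformly bounded on $1\leq|z|\leq q$ and holomorphic inside. For $|z|=1$, the operators $\ol\Phi_b(z)=\Phi_b(qz)^*$ are the components of the unitary vertex operator of $\ol V$. In particular, $\sum_b\Phi_b\,q^{-2D}\Phi_b^*=q^{-2D}$.
\item There is a real-analytic unimodular function $r_\la$ on $S^1$ such that, on $\cH_\la$,
\begin{equation}\label{eq:exchange}
r_\la(z/w)\,\bR(z/w)\,\Phi(z,w)=\Phi(w,z)\qquad(|z|=|w|=1).
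\end{equation}
\end{enumerate}
\end{theorem}

The proof occupies Sections~\ref{ss:conv}--\ref{ss:unit}. By (a), equation \eqref{eq:exchange} is equivalent to
\begin{equation}\label{eq:wick}
\Phi(z)\Phi(w)^*=r_\la(w/z)\,(1\ten\Phi(w)^*)\,(\bR(w/z)\ten1)\,(1\ten\Phi(z)).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:vo}: convergence}\label{ss:conv}
We first work over $\Q(q)$. By \eqref{eq:dual} and uniqueness, the operators $q^{-D}\Phi_b^*q^D$ are proportional to the components of the vertex operator of $\ol V$, which preserves crystal lattices. Hence the coefficient of $z^n$ in
\[
G(z)=\sum_{b,b'}\ip{\Phi_{b'}v_\la,\,z^D\Phi_bv_\la}\ b\ten b'
\]
is $O(q^{C-2n})$ in the $q^{-1}$-adic sense, with $C$ independent of $n$.

The series $G$ is the leading coefficient of an intertwiner $L(\la)\to V(z)\ten\ol V(q)\ten\wh L(\la)$. By \eqref{eq:count}, $G=\gamma G_0$, where $G_0$ is a polynomial vector without zeros and $\gamma$ is a scalar series with $\gamma(0)=1$. For $\mathfrak{sl}_2$, this reduction to a scalar is used in \cite{IIJMNT93}.

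The qKZ equation \cite{FR92} reads $G(Pz)=A(z)G(z)$. Here $P$ is a positive rational power of $q$, and $A$ is a universal R-matrix or its inverse, up to constant matrices and a shift by a power of $q$. By Section~\ref{ss:R}, there are $\pi,\pi'\in\cP$ such that $A/\pi$ and $A^{-1}/\pi'$ are Laurent polynomials. As $G_0$ has no zeros, the series
\[
\frac{\gamma(Pz)}{\gamma(z)\pi(z)}\qquad\text{and}\qquad\frac{\gamma(z)}{\gamma(Pz)\pi'(z)}
\]
are polynomials. Their product lies in $\cP$, so each of them does. Hence $\gamma(Pz)/\gamma(z)\in\cP$, and therefore $\gamma\in\cP$.

After cancellations, a factor $(1-\zeta q^{-m}z)^{-1}$ of $\gamma$ gives a pole of $G$. The bound on the coefficients forces $m\geq2$. Let $\gamma_+$ collect the factors of $\gamma$ with $m>0$. Then $G/\gamma_+$ is a polynomial. Its coefficients are analytic in a root of $s$ on $[0,1)$, since those of $G$ and $\gamma_+^{-1}$ are. For real $q>1$, it follows that $G$ converges on $|z|<q^2$. Thus $\Phi v_\la\in V\ten\cD_{\si\la}$, and $\|\Phi v_\la\|$ is continuous in $s\in[0,1)$.

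\subsection{Proof of Theorem~\ref{thm:vo}: unitarity}\label{ss:unit}
Now $\Phi$ maps $L(\la)$ into $V\ten\cD_{\si\la}$. The form $\ip{\Phi u,\Phi u'}$ is $*$-invariant, so $\Phi$ is an isometry once $\|\Phi v_\la\|=1$. For $|z|=|w|=1$ and $\mu=\si\la$, consider the bounded operators
\[
\Phi(z)\Phi(w)^*\qquad\text{and}\qquad(1\ten\Phi(w)^*)(\bR(w/z)\ten1)(1\ten\Phi(z)).
\]
Both define intertwiners $V(w)\ten L(\mu)\to V(z)\ten\wh L(\mu)$. There is no domain problem, because for each $i$ all spaces are orthogonal sums of finite-dimensional $U_{q_i}(\mathfrak{sl}_2)$-modules. By \eqref{eq:dual} and \eqref{eq:count}, the two operators are linearly dependent for generic $z/w$, hence also for $z=w$. There the second is the identity, so $\Phi\Phi^*=1$. The matrix entries of $\Phi$ are continuous in $s$, and (a) follows.

Apply this to $\ol V$. Its unitary vertex operator has components $\kappa\,q^{-D}\Phi_b^*q^D$ for some $\kappa>0$. Multiplying on the right by $q^{-D}$ and taking Hilbert--Schmidt norms gives $\Tr_{\cH_{\si\la}}q^{-2D}=\kappa^2\Tr_{\cH_\la}q^{-2D}$. Since $\si$ is a diagram automorphism, $\kappa=1$. So $\Phi(z)$ is bounded on $|z|=q$, and the three circles theorem gives (b).

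By (b), $\Phi$ maps $\Dom(r^D)$ boundedly to $V\ten\Dom(r^D)$ for $1\leq r\leq q$. Hence $\ip{\Phi(w,z)u,\bR(z/w)\Phi(z,w)u'}$ is a $*$-invariant form on $L(\la)$, which proves \eqref{eq:exchange}. For $u\in L(\la)_n$,
\begin{equation}\label{eq:two}
\Phi(z,w)u=w^{D-n}(1\ten\Phi)\,\Phi(z/w)u
\end{equation}
is holomorphic for $q^{-1/2}<|z|,|w|<q^{1/2}$. So $r_\la$ is analytic. \qed

\subsection{Analytic vectors and poles}

\begin{lemma}\label{lem:analytic}
There is $r>1$ such that, for all $u\in\bigoplus_\la L(\la)$, the $\cH$-valued functions $\Phi_b(w)^*u$ and $\Phi_b(w)^*\Phi_{b'}(z)u$ extend holomorphically from $|z|=|w|=1$ to $r^{-1}<|z|,|w|<r$.
\end{lemma}

\begin{proof}
Let $f$ be one of these functions. By \eqref{eq:wick}, the inner product of two values of $f$ is a combination of inner products of components of $\Phi(\cdot)u$ or $\Phi(\cdot,\cdot)u$. The coefficients are entries of $r_\la\bR$. By \eqref{eq:two}, this inner product extends to a neighbourhood of the torus that does not depend on $u$. Its diagonal Fourier coefficients are the squared norms of those of $f$.
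\end{proof}

For $d\geq0$, let $\cF_d=\{u\in L(\la):\Phi[k]u=0\text{ for }k<-d\}$. These are the vectors on which $\Phi(z)$ has a pole of order at most $d$ at $z=0$.

\begin{lemma}\label{lem:F0}
$\cF_0=\C v_\la$.
\end{lemma}

\begin{proof}
The space $\cF_0$ is spanned by weight vectors and is stable under all $E_i$. If it were larger than $\C v_\la$, it would contain some $F_iv_\la\neq0$. Put $\mu=\si\la$ and $\Phi[0]v_\la=y\ten v_\mu$. The coefficient of $z^{-d_i}$ in $\Phi(z)F_iv_\la$ shows that $F_iy=0$. As $y$ has weight $\la-\mu$ and $\la_i>0$, this gives $\mu_i>0$ and $E_i^{\mu_i}y=0$. This contradicts \eqref{eq:count} at level $\ell-1$.
\end{proof}

\subsection{The energy function}
Write $p'=(p_2,p_3,\dots)$. At $s=0$, equation \eqref{eq:exchange} shows that $\bR(z)=z^e$ for a function $e:B\times B\to\Z$, and that $e(p_1,p_2)-D(p)+2D(p')-D(p'')$ is constant on $B(\la)$. Hence
\begin{equation}\label{eq:D}
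D(p)=\sum_{x\geq1}x\,\big(e(p_x,p_{x+1})-e(g^\la_x,g^\la_{x+1})\big).
\end{equation}
It also follows that $\tilde f_i$ changes $e(b,b')$ by $d_i$ if it acts on $b$, and by $-d_i$ if it acts on $b'$.

\begin{lemma}\label{lem:peierls}
There are $\bar e\in\mathbb R$ and $u:B\to\mathbb R$ such that $\hat e(b,b')=e(b,b')-\bar e+u(b)-u(b')$ vanishes on ground pairs and is positive on all other pairs.
\end{lemma}

\begin{proof}
Let $C\in B^{\ten k}$ be a word, read cyclically, where the order of $\si$ divides $k$. By \eqref{eq:D},
\[
D(C^{\ten n}\ten g^\la)=\tfrac12k^2n^2\,(\text{mean of $e$ on }C-\text{mean of $e$ on }g^\la)+O(n).
\]
Since $D\geq0$, all ground paths have the same mean $\bar e$, and no cycle has a smaller one. We claim that a cycle $C$ of mean $\bar e$ consists of ground pairs.

For such a cycle $D(C^{\ten n}\ten g^\la)=O(n)$, so $C$ has weight zero by \eqref{eq:parabola}. Put $\nu=\ve(C)=\varphi(C)$, of level $\ell'\geq\ell$. If $\ell'=\ell$, then $C^{\ten n}\ten g^\nu$ is the highest element of $B(\nu)$, and the claim holds.

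Suppose $\ell'>\ell$. Choose a translation $w=s_{i_j}\cdots s_{i_1}$ in the affine Weyl group, with reduced length $j\leq n-2$, such that $|\ol{w\nu}|$ is of order $n$. Apply $\tilde f_{i_1}^{\,n_1},\dots,\tilde f_{i_j}^{\,n_j}$ to $C^{\ten n}$ in this order, where $n_r=(s_{i_{r-1}}\cdots s_{i_1}\nu)_{i_r}$. A word ending in $C$ has $\ve\geq\nu$, while a power of $C$ has $\varphi=\nu$. So, by induction, the $r$-th step is defined and changes only the first $r$ blocks.

The resulting word $y$ has weight $w\nu-\nu$. Each $\tilde f_i$ has increased \eqref{eq:D} by $d_i$. Using the extremal case of \eqref{eq:parabola} at level $\ell'$, we get
\[
D(y\ten g^\la)=(\rho,\nu-w\nu)+O(n)=\frac{h^\vee}{2\ell'}|\ol{w\nu}|^2+O(n).
\]
For large $n$ this contradicts \eqref{eq:parabola} at level $\ell$, and the claim follows.

Now subtract a small positive constant from $e-\bar e$ on all non-ground pairs. Every cycle still has non-negative sum, so shortest paths give a potential $u$ making every term non-negative. The terms on a ground cycle sum to zero, so they vanish.
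\end{proof}

\section{Representations of the spin algebra}\label{s:spin}

In this section, we show that $\cH$ is the path representation of the spin algebra, up to an almost local automorphism.

\subsection{Almost local observables}
Let $\cA_I$ be the $C^*$-algebra $\bigotimes_{x\in I}\End(V)$, let $\cA=\cA_{[1,\infty)}$, and let $S$ be the shift to the right. An element $a\in\cA_\Z$ is \emph{almost local} if $\dist(a,\cA_{[-n,n]})=O(n^{-\infty})$. These elements form a Fr\'echet algebra. Let $a\mapsto a^+$ be the trace-preserving conditional expectation onto $\cA$, and put
\[
\ad(a)=\sum_{x\in\Z}[S^xa,\cdot\,],\qquad \ad^+(a)=\sum_{x\geq0}[(S^xa)^+,\cdot\,].
\]
We use the following standard facts \cite{NSY19,KS22}.
\begin{enumerate}[label=(L\arabic*)]
\item For a smooth family $a_t$ of self-adjoint almost local elements, $\dot\alpha_t=i\,\alpha_t\circ\ad(a_t)$ has a unique solution with $\alpha_0=\mathrm{id}$. It consists of automorphisms which commute with $S$, preserve almost locality, and depend smoothly on parameters.
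\item Likewise $\ad^+(a_t)$ generates automorphisms $\alpha_t^+$ of $\cA$. For almost local $A$ we have $\|\alpha_t(S^xA)-\alpha^+_t((S^xA)^+)\|=O(x^{-\infty})$, locally uniformly in parameters.
\item If $\ad(a)=0$, then $a=c+y-Sy$ with $c$ a scalar and $y$ almost local, depending continuously on $a$. In particular, $\ad^+(a)$ is inner.
\end{enumerate}

The algebra $\cA_{[1,n]}$ acts on $\cH$ through the unitary $\Phi(1,\dots,1):\cH\to V^{\ten n}\ten\cH$. This defines a representation of $\cA$, and $S$ extends to all bounded operators by $S(Y)=\Phi^*(1\ten Y)\Phi$.

A self-adjoint operator $Y$ preserving each $\cH_\la$ \emph{has density} $a$ if there is $y=y^*\in\cA$ such that $[Y-y,A]=\ad^+(a)A$ for all local $A$. It suffices to check this as an identity of forms on a core. It then extends to almost local $A$, so $Y-y$ implements the dynamics generated by $\ad^+(a)$. By (L3), the notion depends only on $\ad(a)$.

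\subsection{The path representation}
Let $\oint$ denote the mean over $S^1$. Set
\[
M(z)=\Phi^*\Phi(z),\qquad N=-\oint M(z)^*\,z\partial_zM(z)=-\sum_kk\,\Phi[k]^*\Phi[k].
\]
The operator $N$ preserves each $L(\la)_n$, so its closure is self-adjoint. It is bounded below by Jensen's inequality. Indeed, for a homogeneous unit vector $u$ we have $\sum_k\|\Phi[k]u\|^2=1$ and $\sum_kq^{2k}\|\Phi[k]u\|^2\leq\dim V$.

The algebra $\cA$ also acts on $\ell^2(B(\la))$ by changing finitely many letters of a path. We call this the \emph{path representation}. Let $\hat e_x=S^{x-1}\hat e$, and let $\wh N$ be the diagonal operator $\sum_{x\geq1}\hat e_x$ on it.

\begin{theorem}\label{thm:spin}\hfill
\begin{enumerate}
\item There is an automorphism $\gamma_s^+$ of $\cA$ whose pullback of $\cH_\la$ is equivalent to the path representation $\ell^2(B(\la))$, for all $\la$. In particular, the $\cH_\la$ are irreducible and pairwise inequivalent.
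\item Under this equivalence $N=\wh N+y_s+c_\la(s)$, where $y_s\in\cA$ is independent of $\la$, and the scalar $c_\la(s)$ is continuous in $s\in[0,1)$.
\item For $|z|=1$, $M(z)$ normalizes $\cA$. The operators $N$ and $M(z)^*NM(z)$ have the same density.
\item A weak$^*$ limit of normal states on $\cH$ with bounded expectation of $N$ is normal.
\end{enumerate}
\end{theorem}

The proof is given in Sections~\ref{ss:loc}--\ref{ss:spinproof}. By (a), two operators with the same density differ by an element of $\cA$ plus a scalar on each $\cH_\la$.

\subsection{Locality}\label{ss:loc}
We first check that $D$ acts as the corner transfer matrix Hamiltonian $\sum_xxh_x$, \emph{cf.}\ \cite{Tha86}. Let $A\in\cA_{[1,n]}$. Then $z^DAz^{-D}$ is the value at $z_1=\dots=z_n=z$ of
\[
\Phi(z_1,\dots,z_n,1)^*\,(A\ten1)\,\Phi(z_1,\dots,z_n,1).
\]
To differentiate a matrix element in $z_j$, move $z_j$ to the last place by \eqref{eq:exchange}. The R-matrices contribute $[h_j+\dots+h_n,A]$, and the last vertex operator contributes nothing, being an isometry. So $\alpha_t=\Ad(e^{itD})$ satisfies $\dot\alpha_t(A)=i\alpha_t([\sum_{x\leq n}xh_x,A])$.

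Compare $\alpha_t$ with the dynamics of $\sum_{x<n}xh_x$ by Duhamel's formula, and iterate $k$ times. With $h=h_1$, this gives
\[
\dist(\alpha_tA,\cA_{[1,n+k]})\leq(2\|h\||t|)^k\binom{n+k-1}{k}\|A\|.
\]
For $k=n$ and $16\|h\||t|\leq1$, the right side is at most $2^{-n}\|A\|$. Composing boundedly many such steps, we find $C$ and $\kappa<1$, locally uniform in $s$, with
\begin{equation}\label{eq:LR}
\dist(\alpha_tA,\cA_{[1,n]})\leq C\kappa^n\|A\|\qquad(A\in\cA_{\{1\}},\ |t|\leq2\pi).
\end{equation}
The same argument shows that $\alpha_t$ preserves $\cA$.

Let $z=e^{it}$, $\bR_x=\bR(z)_{x,x+1}$ and $C_n=\bR_n\cdots\bR_1$. Equation \eqref{eq:exchange} gives, up to unimodular scalars on each $\cH_\la$,
\begin{equation}\label{eq:MM}
M(z)=C_n^{-1}S^n(M(z)),\qquad M(z)M(w)=y(z,w)\,M(w)M(z),
\end{equation}
where $y(z,w)=\bR(z)^{-1}\bR(z/w)\bR(w)\in\cA_{[1,2]}$. Since $M(z)=S(z^D)z^{-D}$, we have $M(z)^*AM(z)=\alpha_tA$ for $A\in\cA_{\{1\}}$. Hence, for $A,A'\in\cA_{\{1\}}$,
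\begin{equation}\label{eq:forget}
\|[C_nAC_n^{-1},S^nA']\|=\|[\alpha_tA,S^n(\alpha_tA')]\|\leq2C\kappa^n\|A\|\|A'\|.
\end{equation}

By \eqref{eq:forget}, adding a further R-matrix at either end of a long product changes the conjugate of a local observable by an exponentially small amount. The derivatives of these increments in $(s,t)$ grow at most polynomially, so by interpolation they are exponentially small too. Therefore
\[
\beta_z=\lim_n\Ad(\bR_n\cdots\bR_{-n})^{-1},\qquad j_z=\lim_n\Ad(\bR_n\cdots\bR_2)\big((z\partial_z\bR_1)\bR_1^{-1}\big)
\]
define an automorphism of $\cA_\Z$ and a self-adjoint almost local element, smooth in $(s,t)$. They satisfy $\partial_t\beta_z=-i\beta_z\circ\ad(j_z)$. By \eqref{eq:MM}, $M(z)$ implements $\beta_z^+$. Differentiating, we see that $N$ has density
\[
n_s=\oint j_z,\qquad\text{with } n_0=e.
\]
Apply the second identity in \eqref{eq:MM} to observables far from the boundary. By (L2), the $\beta_z$ commute with each other, and hence with every $\ad(j_w)$. The operator $M(z)^*NM(z)$ has density $\beta_z^{-1}(n_s)$, so Theorem~\ref{thm:spin}(c) follows.

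\subsection{Deformation to the crystal limit}\label{ss:flow}
The next step is a form of the spectral flow of \cite{BMNS12}, with periodicity in place of a gap. Let $\theta_t=\exp(it\ad(n_s))$. Since the $\ad(j_z)$ commute and $\beta_z$ is a closed loop, $\theta_{2\pi}=\mathrm{id}$. Differentiating in $s$ gives $\int_0^{2\pi}\ad(\theta_t\partial_sn_s)\,dt=0$. Put
\[
g_s=\frac1{2\pi}\int_0^{2\pi}t\,\theta_t(\partial_sn_s)\,dt.
\]
Integration by parts yields $\ad(\partial_sn_s)=i[\ad(n_s),\ad(g_s)]$. Let $\gamma_s$ solve $\partial_s\gamma_s=-i\ad(g_s)\circ\gamma_s$ with $\gamma_0=\mathrm{id}$. Then $\gamma_s^{-1}\ad(n_s)\gamma_s$ is constant, so
\[
\ad(n_s)=\ad(\gamma_s e)=\ad(\gamma_s\hat e).
\]
By (L2) and (L3), there is $y_s\in\cA$, norm continuous in $s$, such that for all local $A$
\begin{equation}\label{eq:flow}
[N-y_s,\gamma_s^+(A)]=\gamma_s^+\big(\ad^+(\hat e)A\big).
\end{equation}

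\subsection{Irreducibility}
Let $\chi_\la$ be the faithful normal state on the bounded operators of $\cH_\la$ with density matrix proportional to $q^{-2D}$. By Theorem~\ref{thm:vo}(b), $\chi_\la\circ S=\chi_{\si\la}$.

\begin{lemma}\label{lem:irr}
The algebra $\cA$ acts irreducibly on $\cH_\la$.
\end{lemma}

\begin{proof}
Let $\mathcal T_\la$ be the commutant. The shift is a state-preserving isomorphism $\mathcal T_{\si\la}\to\mathcal T_\la$. The group $\alpha_t$ preserves $\mathcal T_\la$, so up to rescaling it is the modular group of $\chi_\la$ there. Hence it commutes with $S$ on the commutants.

Let $P\in\mathcal T_\la$ be a non-zero projection commuting with $D$. Then each $P_n=S^{-n}P$ commutes with $D$, and $\Phi[k]P_n=(1\ten P_{n+1})\Phi[k]$. The lowest degree in the range of $P_n$ cannot decrease for ever. So for some $n$ a lowest vector in this range lies in $\cF_0$. By Lemma~\ref{lem:F0}, $P_n$ fixes the highest weight vector. Applying $\Phi[0]$, the same holds for all larger $n$. This cannot be true of both $P$ and $1-P$, so $P=1$.

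A non-zero homogeneous element of $\mathcal T_\la$ is therefore a multiple of a unitary. It has degree zero, because $D$ is bounded below. Hence $\mathcal T_\la=\C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spin}}\label{ss:spinproof}
We first note that a state $\chi$ of $\cA$ with $\sum_x\chi(\hat e_x)<\infty$ is normal for the sum of the path representations. In its GNS space, let $P_{n,\la}$ project onto the configurations that agree with $g^\la$ beyond site $n$. These projections increase to central projections, whose sum is $1$ by Lemma~\ref{lem:peierls}. A vector in the range of $P_{n,\la}$ gives a state on $\cA_{[1,n]}$ times the pure product state $g^\la$, and this is normal.

Now let $\cA$ act on $\cH_\la$ through $\gamma_s^+$, and put $Y=N-y_s\geq-C$. For a word $w$ of length $n+1$, let $w'$ be obtained by replacing its first $n$ letters by a fixed ground word. Put $A_w=|w'\rangle\langle w|$. By \eqref{eq:flow}, $[Y,A_w]=(\hat e(w')-\hat e(w))A_w$, where $\hat e(w)$ is the sum over adjacent pairs. For a unit vector $u\in\Dom Y$, this gives
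\[
\ip{u,Yu}=\sum_w\ip{A_wu,YA_wu}+\sum_w\big(\hat e(w)-\hat e(w')\big)\|A_wu\|^2\geq\sum_{x\leq n}\ip{u,\hat e_xu}-C'.
\]
By the first paragraph and Lemma~\ref{lem:irr}, $\cH_\la$ is equivalent to some $\ell^2(B(\mu))$.

The state $\chi_\la$ extends to a periodic state on $\cA_\Z$, weak$^*$ continuous in $s$ by Theorem~\ref{thm:vo}(a). Evaluating it far from the boundary and using (L2), we see that $\chi_\la\circ\gamma_s$ is the periodic product state $g^\mu$. At $s=0$ it is $g^\la$. Hence $\mu=\la$, which proves (a).

By \eqref{eq:flow} and irreducibility, $N-y_s-\wh N$ is a scalar $c_\la(s)$. We have $\chi_\la(N)=\chi_\la(D)-\chi_{\si\la}(D)=0$, since $\si$ is a diagram automorphism. Therefore
\[
-c_\la(s)=\chi_\la(y_s)+\sum_{x\geq1}\chi_\la\big(\gamma_s^+\hat e_x-\gamma_s\hat e_x\big),
\]
where we used $\chi_\la(\gamma_s\hat e_x)=0$. The series converges locally uniformly by (L2). This proves (b). Part (d) follows from (b) and the first paragraph. \qed

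\section{Boundary transfer matrices}\label{s:T}

In this section, we introduce the boundary and prove that ratios of eigenvalues are elliptic functions. The data are those of Section~\ref{ss:setting}.

\subsection{Unitary K-matrices}
Recall from \cite{Kol14,AV} that $\Uk$ is generated by certain $K_h$, the $E_i$ with $i\in X$, and elements $B_i$ such that $B_i-F_i$ lies in $U_q(\wh{\mathfrak n}^+)K_i^{-1}$. We need two results of Appel and Vlaar, which hold for $q\in\C^\times$ not a root of unity.
\begin{enumerate}[label=(K\arabic*)]
\item If $W$ is an irreducible finite-dimensional $\Uq$-module, then $W(z)$ is irreducible over $\Uk$ for all but finitely many $z$. This is \cite[Cor.~6.1.2]{AV} and its proof, which rests on the fact that the $F_i$ generate $\End(W)$ \cite[Cor.~6.2.5]{AV}.
\item For some $c\in\C^\times$ and generic $z$, there is a non-zero $\Uk$-intertwiner $W(z)\to W^{\omega\tau}(c/z)$ \cite[Lemma~5.1.1]{AV}.
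\end{enumerate}

\begin{prop}\label{prop:K}
After replacing $\Uk$ by its image under a shift of modulus one, there is a rational intertwiner $\bK(z):V(z)\to V(z^{-1})$ which is unitary on $S^1$. It satisfies
\begin{equation}\label{eq:RE}
\bR(\tfrac zw)\,\bK(w)_1\,\bR(\tfrac1{zw})\,\bK(z)_1=\bK(z)_1\,\bR(\tfrac1{zw})\,\bK(w)_1\,\bR(\tfrac zw).
\end{equation}
\end{prop}

\begin{proof}
By (K1), (K2) and $\tau$-symmetry, there is $a$ such that $V(z)\cong V(a^2/z)$ over $\Uk$ for generic $z$. The Hermitian dual of $V(z)$ is $V(1/\bar z)$. As $\Uk$ is $*$-invariant, we obtain $V(z)\cong V(|a|^4z)$. By (K1), some non-empty monomial in the $F_i$ has non-zero trace on $V$. The trace of the same monomial in the $B_i$ on $V(z)$ is a non-constant Laurent polynomial. Hence $|a|=1$, and a shift of $\Uk$ makes $a=1$.

The intertwining equations are linear, so they have a rational solution $\bK(z)$. By Schur's lemma, $\bK(z)^*\bK(z)$ is a scalar on $S^1$. By the Fej\'er--Riesz theorem, a rational factor makes it $1$. Both sides of \eqref{eq:RE} are intertwiners on $V(z)\ten V(w)$, so they are proportional by (K1). They have the same determinant and agree at $z=w$, so they are equal.
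\end{proof}

The shift is implemented on $\cH$ by the unitary $a^{-D}$, so it does not affect the branching law.

\begin{remark}\label{rmk:exist}
For every $q>1$ there is a $*$-invariant QSP subalgebra with involution $\tau$. Take $X=\emptyset$ and $B_i=F_i+q_i^{-a_{i,\tau(i)}/2}E_{\tau(i)}K_i^{-1}$. Then $B_i^*$ is a multiple of $K_i^{-1}K_{\tau(i)}B_{\tau(i)}$.
\end{remark}

\subsection{The joint spectrum}
For $|z|=1$, formula \eqref{eq:T} defines the unitary operator $T(z)=M(z^{-1})^*\,\bK(z)_1\,M(z)$. Let $p(z)$ be a common denominator of $\bK(z)$ without zeros on $S^1$. Put
\begin{equation}\label{eq:h0}
h_0=\tfrac12\big(\bK(1)_1^*\,h_1\,\bK(1)_1-h_1-\bK(1)_1^*\,\bK'(1)_1\big).
\end{equation}
For an analytic unimodular function $\La$ on $S^1$, let $\cE(\La)=-\frac12\La'(1)/\La(1)$, and let $\nu(\La)$ be minus its winding number.

\begin{theorem}\label{thm:T}\hfill
\begin{enumerate}
\item The $T(z)$ commute. Every $Y$ in the von Neumann algebra they generate satisfies $\ip{u,Yxu'}=\ip{x^*u,Yu'}$ for $x\in\Uk$ and $u,u'\in L(\la)$.
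\item The joint spectral measure on $\cH_\la$ is carried by functions $\La$ such that $p\La$ is holomorphic on a fixed neighbourhood of $1\leq|z|\leq q$. Let $\Sigma_\la$ be its support for locally uniform convergence of $p\La$, and $\Sigma=\bigcup_\la\Sigma_\la$.
\item The ratio of two elements of $\Sigma$ is unimodular on $|z|=1$ and $|z|=q$. Its zeros and poles between these circles lie in a fixed compact subset of $1<|z|<q$.
\item On $\Sigma$, the functions $\cE$ and $\nu$ are bounded below and have compact sublevel sets. Each is bounded by a linear function of the other.
\item The operator $H=\cE(T)$ implements the dynamics of $\sum_{x\geq0}h_x$. The operator $N_\bK=\nu(T)$ has the same density as $2N$.
\item The restriction of $M(z)$ to an eigenspace of $N_\bK$ extends holomorphically, in norm, across $S^1$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:T}, parts (a) and (b)}
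By \eqref{eq:exchange},
\[
\Phi(w^{-1},z^{-1})\,T(w)T(z)=r_\la(\tfrac1{zw})\,\bK(w)_1\bR(\tfrac1{zw})\bK(z)_1\,\Phi(z,w).
\]
Exchanging $z$ and $w$, we see that commutativity follows from \eqref{eq:RE}. In the same way, any product of transfer matrices has the form $\Phi(w_1,\dots,w_n)^*(Y\ten1)\Phi(z_1,\dots,z_n)$ with $Y$ a $\Uk$-intertwiner. As $\Uk$ is a right coideal, such a product satisfies the identity in (a). Moreover $T(z)^*$ is proportional to $T(z^{-1})$ by (K1). Taking weak limits proves (a).

The function
\[
p(z)T(z)=\sum_{b,b'}p(z)\bK_{bb'}(z)\,\Phi_b(\bar z)^*\,\Phi_{b'}(z)
\]
is holomorphic on $1<|z|<q$ and strongly continuous up to the boundary. At $z=qw$ with $|w|=1$, the operators in this sum are $\ol\Phi_b(w^{-1})\ol\Phi_{b'}(w)^*$. Applying \eqref{eq:wick} for $\ol V$, we get
\begin{equation}\label{eq:cross}
(pT)(qw)=\ol\Phi(w)^*\,(\widetilde\bK(w)\ten1)\,\ol\Phi(w^{-1}).
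\end{equation}
The matrix $\widetilde\bK(w)$ is analytic on $S^1$, and depends on $\la$ only through a unimodular factor.

By analytic continuation, \eqref{eq:cross} satisfies the identity in (a). So $\widetilde\bK(w)\ten1$ intertwines the actions of $\Delta(x)$, $x\in\Uk$. For a generator $x$, the element $\Delta(x)$ is $x\ten K_h$ plus terms whose second leg has non-zero weight. The matrix element at the highest weight vector then shows that $\widetilde\bK(w)$ is an intertwiner $\ol V(w^{-1})\to\ol V(w)$. By (K1), it is a multiple of a unitary. Hence $|(pT)(qw)|$ is a scalar independent of $\la$.

By Lemma~\ref{lem:analytic} for $V$ and $\ol V$, the functions $p(z)T(z)u$ with $u\in L(\la)$ are holomorphic on a common neighbourhood of $1\leq|z|\leq q$. In the spectral representation their Laurent series converge almost everywhere. This proves (b).

\subsection{Proof of Theorem~\ref{thm:T}, parts (c)--(f)}
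Fix $\La_0\in\Sigma$ and let $g=\La/\La_0$. We have just seen that $g$ is unimodular on both circles. Its poles are bounded by the zeros of $p\La_0$. So there are collars around both circles, independent of $\La$, in which $g$ has no pole. By Schwarz reflection it has no zero in smaller collars. This proves (c).

Let $\mathsf G(z,a)\geq0$ be the Green function of the annulus. Then
\begin{equation}\label{eq:green}
-\log|g(z)|=\sum_{\text{zeros }a}\mathsf G(z,a)-\sum_{\text{poles }a}\mathsf G(z,a).
\end{equation}
On $S^1$, the radial derivative of the left side is $-zg'/g$. That of $\mathsf G(z,a)$ lies between two positive constants when $a$ is in the compact set of (c). The number of poles is bounded. So $\cE(\La)$ and $\nu(\La)$ are each bounded above and below by increasing linear functions of the number of zeros. Formula \eqref{eq:green} also shows that the functions $g$ with a bounded number of zeros form a relatively compact family. This proves (d).

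On each eigenspace of $N_\bK$, the function $T(z)$ is therefore analytic in norm near $S^1$. These eigenspaces span a core for $H$ and $N_\bK$. The operator $T(z)$ implements the automorphism $(\beta^+_{1/z})^{-1}\circ\Ad\bK(z)_1\circ\beta^+_z$ of $\cA$. Differentiating at $z=1$ gives the statement about $H$. At a general point, $-T(z)^*z\partial_zT(z)$ has density $j_z+\beta_z^{-1}\beta_{1/z}(j_{1/z})$. By Section~\ref{ss:loc}, this may be replaced by $j_z+j_{1/z}$. Averaging over $S^1$ proves (e).

Finally, $M(z^{-1})=\bK(z)_1M(z)T(z)^{-1}$. On an eigenspace of $N_\bK$, the right side is bounded and holomorphic for $|z|$ slightly larger than $1$. This proves (f). \qed

\section{Particles at infinity}\label{s:inf}

In this section, we describe sequences of states of bounded energy which tend weakly to zero. We deduce that the spaces $\cF_d$ are finite-dimensional.

\subsection{Ultrapowers}\label{ss:ultra}
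Fix a free ultrafilter on $\mathbb N$. In the Hilbert space ultrapower of $\cH_\la$, let $\cK_\la$ be the closed span of the bounded sequences $(u_k)$ that tend weakly to zero along the ultrafilter and have $\ip{u_k,Nu_k}$ bounded. By Theorems~\ref{thm:spin} and \ref{thm:T}, it is stable under $\cA$ and the unitaries $M(z)$ and $T(z)$. The operators $N$ and $N_\bK$ induce self-adjoint operators on it. We mark induced operators by the superscript $\infty$. An eigenspace of $N_\bK^\infty$ lies in the ultrapower of the corresponding eigenspace of $N_\bK$.

By Theorem~\ref{thm:spin}(d), there are Hilbert spaces $\cS_{\mu\la}$ such that
\[
\cK_\la=\bigoplus_\mu\cH_\mu\ten\cS_{\mu\la}
\]
as a representation of $\cA$. Two unitaries which implement the same automorphism of $\cA$ differ by an element of the commutant. Hence, on each summand and for $|z|=1$,
\begin{equation}\label{eq:factor}
\begin{gathered}
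N^\infty=N\ten1+1\ten\Omega,\qquad M^\infty(z)=M(z)\ten t(z),\\
T^\infty(z)=T(z)\ten t(z^{-1})^{-1}t(z).
\end{gathered}
\end{equation}
Here $\Omega$ is self-adjoint and bounded below, and $t(z)$ is unitary with $t(1)=1$. Neither depends on $\bK$.

\subsection{Particle factors}

\begin{theorem}\label{thm:inf}\hfill
\begin{enumerate}
\item The spectrum of $\Omega$ consists of positive integers. The $t(z)$ commute with $\Omega$ and with each other. On each eigenspace of $\Omega$, $t(z)$ extends holomorphically to $r^{-1}<|z|<q$ for some $r>1$.
\item Let $\ft(z)$ be a point of the joint spectrum of the $t(z)$ on an eigenspace of $\Omega$ in $\cS_{\mu\la}$. If $\La\in\Sigma_\mu$, then $\La(z)\ft(z)/\ft(z^{-1})$ lies in $\Sigma_\la$.
\item The function $\ft$ is holomorphic on $1\leq|z|\leq q$, is unimodular on both circles, and has a zero between them. Moreover $-\ft'(1)\geq m$, for a constant $m>0$ depending only on $V$ and $q$.
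\end{enumerate}
\end{theorem}

We call these functions $\ft$ \emph{particle factors}.

\subsection{Proof of Theorem~\ref{thm:inf}}
We begin with the dependence on $s$. In the path representation, the spaces $\cK_\la$ and $\cS_{\mu\la}$ are independent of $s$. By Theorem~\ref{thm:spin}(b),
\begin{equation}\label{eq:offset}
\Omega(s)=\Omega(0)+\delta(s),
\end{equation}
where $\delta(s)=(c_\la-c_\mu)(s)-(c_\la-c_\mu)(0)$ is continuous.

At $s=0$, $N$ acts on a path $p$ by $D(p)-D(p')$. The operator $\tilde f_i$ raises this number by $d_i$ if it acts on $p_1$, and preserves it otherwise. On a ground path it acts on $p_1$. So $N$ is zero on ground paths and a positive integer on all other paths. Evaluating \eqref{eq:factor} on $g^\mu\ten\cS_{\mu\la}$, we see that $\Omega(0)$ has spectrum in $\Z_{>0}$.

Now let $s>0$. By Theorem~\ref{thm:spin}(c), $t(z)^*\Omega\,t(z)-\Omega$ is a scalar. It vanishes because $\Omega$ is bounded below. Fix an eigenspace $\cS$ of $\Omega$, and an eigenvector $u\in\cH_\mu$ of $N_\bK$. By Theorem~\ref{thm:T}(e), $u\ten\cS$ lies in an eigenspace of $N_\bK^\infty$. By Theorem~\ref{thm:T}(f), $M^\infty(z)$ is holomorphic near $S^1$ on this space. So $t(z)$ is holomorphic near $S^1$ on $\cS$.

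By \eqref{eq:MM}, $t(w)t(z)t(w)^{-1}=c(z,w)\,t(z)$ for $w\in S^1$, with a scalar $c$ holomorphic in $z$ near $S^1$. Taking norms gives $|c|=1$ on an open set. Hence $c(z,w)=c(1,w)=1$, and the $t(z)$ commute.

The formula defining $N$ passes to the ultrapower on $u\ten\cS$, by uniform analyticity. It gives $\Omega=-\oint t(z)^*z\partial_zt(z)$ on $\cS$. So each eigenvalue of $\Omega$ is minus a winding number, and hence an integer. By Remark~\ref{rmk:exist}, this holds for every $s\in(0,1)$. The function $\delta$ in \eqref{eq:offset} is thus integer-valued, so it is zero. In particular, no $\ft$ is constant.

The operator $M(z)$ is bounded and holomorphic on $1<|z|<q$, and is nowhere zero on $\cH_\mu$. The vectors $u$ span a dense subspace. Hence $t(z)$ extends to this annulus, with $M^\infty(z)=M(z)\ten t(z)$. Let $m_\la(z)$ be the norm on $\cH_\la$ of the row of operators $(e_{bb'}M(z))_{b,b'}$, where $e_{bb'}$ are the matrix units at the first site. Then $\|t(z)\|\,m_\mu(z)\leq m_\la(z)$. We have $m_\la(z)^2=\|\sum_b\Phi_b(z)\Phi_b(z)^*\|$. This is a log-convex, lower semicontinuous function of $\log|z|$, equal to $1$ at $|z|=q$ by Theorem~\ref{thm:vo}(b). So it tends to $1$ as $|z|\to q$. By the maximum principle, $\|t(z)\|\leq1$ on the annulus. This completes (a).

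The product of an eigenspace of $N_\bK$ in $\cH_\mu$ with $\cS$ lies in the ultrapower of an eigenspace of $N_\bK$ in $\cH_\la$. Passing to an ultrapower does not enlarge the joint spectrum, so \eqref{eq:factor} gives (b).

By (b) and Theorem~\ref{thm:T}(c), the function $\ft(z)/\ft(z^{-1})=\ft(z)\ol{\ft(\bar z)}$ is unimodular on $|z|=q$, and its zeros in the annulus lie in a fixed compact set. Since $|\ft|\leq1$, the same is true of $\ft$, which therefore extends by reflection. Being non-constant, it has a zero. Formula \eqref{eq:green} for $\ft$ then bounds $-\ft'(1)$ below by a positive constant. The set of particle factors does not depend on $\bK$, and (c) follows. \qed

\subsection{Vectors with a pole of bounded order}

\begin{prop}\label{prop:F}
The space $\cF_d$ is finite-dimensional for every $d$.
\end{prop}

\begin{proof}
Otherwise it contains homogeneous unit vectors $u_k$ whose degrees tend to infinity. They satisfy $\ip{u_k,Nu_k}\leq d$, so they define a unit vector in $\cK_\la$. Also $\|M(z)u_k\|\leq|z|^{-d}$ for $0<|z|\leq1$. Let $u\neq0$ be a component of this vector in some $\cH_\mu\ten\cS$, with $\cS$ an eigenspace of $\Omega$. Then $y(z)=(M(z)\ten t(z))u$ extends holomorphically from $S^1$ to the punctured disc.

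The operators $M(1/\bar z)^*$ and $t(1/\bar z)^*$ are holomorphic on $q^{-1}<|z|<1$. On $S^1$ they are inverse to $M(z)$ and $t(z)$. Hence $x(z)=(M(1/\bar z)^*\ten1)y(z)$ is holomorphic on this annulus and satisfies
\[
(1\ten t(1/\bar z)^*)\,x(z)=u.
\]
Decompose over the joint spectrum of the $t(z)$. For almost every $\ft$ we get a holomorphic function $x_\ft(z)$ with $\ol{\ft(1/\bar z)}\,x_\ft(z)=u_\ft$. By Theorem~\ref{thm:inf}(c), the left side vanishes somewhere. Thus $u=0$, a contradiction.
\end{proof}

\section{Boundary states and the spectrum}\label{s:main}

In this section, we prove the three theorems of the introduction, in reverse order.

\subsection{Proof of Theorem~\ref{thm:3}}
The space $L(\la)$ has countable dimension and is dense in $\cH_\la$. So for almost every $\La$ there is an evaluation map $\mathrm{ev}_\La:L(\la)\to\cH_{\la,\La}$ with dense image. By Theorem~\ref{thm:T}(a), almost everywhere
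\[
\ip{\mathrm{ev}_\La(u),\mathrm{ev}_\La(xu')}=\ip{\mathrm{ev}_\La(x^*u),\mathrm{ev}_\La(u')}\qquad(x\in\Uk).
\]
Hence the image is a unitary quotient of the $\Uk$-module $L(\la)$. It remains to bound its dimension.

The squared Hilbert--Schmidt norm of $\mathrm{ev}_\La$ on $L(\la)_n$ has integral $\dim L(\la)_n$. So it grows subexponentially in $n$ for almost every $\La$. Given $\xi\in\cH_{\la,\La}$, define $\psi_n\in L(\la)_n$ by $\ip{\psi_n,u}=\ip{\xi,\mathrm{ev}_\La u}$ for $u\in L(\la)_n$. The map $\xi\mapsto\psi=(\psi_n)\in\wh L(\la)$ is injective.

For $y\in L(\si\la)_k$, consider the row vector $f(z)$ with entries
\[
f_b(z)=\sum_nz^{n-k}\ip{\psi_n,\Phi_b^*y}.
\]
By Lemma~\ref{lem:analytic}, it is holomorphic on a neighbourhood of the closed unit disc, apart from a pole at $0$. On $S^1$ it is the pairing of $\xi$ with the fibre component of $\Phi_b(z)^*y$. The identity $\Phi(z^{-1})^*=T(z)\Phi(z)^*(\bK(z)^{-1}\ten1)$ therefore gives, for almost every $\La$ and all $\xi$ and $y$,
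\begin{equation}\label{eq:RH}
f(z^{-1})=\La(z)\,f(z)\,\bK(z)^{-1}\qquad(|z|=1).
\end{equation}
This is \eqref{eq:bs} for the formal vector $\psi$.

Write $\bK(z)^{-1}=P(z)/\pi(z)$, with $P$ a polynomial matrix and $\pi$ a polynomial without zeros on $S^1$. Factorize $\La(z)/\pi(z)=z^{-l}a(z)/\tilde a(z^{-1})$, where $a$ and $\tilde a$ are holomorphic and zero-free on the closed disc. Put $d=\max(l,0)$. Then \eqref{eq:RH} reads
\[
\tilde a(z^{-1})f(z^{-1})=z^{-l}a(z)f(z)P(z).
\]
If $f$ vanishes to order greater than $d$ at $0$, the two sides glue to an entire function vanishing at infinity. In that case $f=0$.

Let $\psi_n$ be the lowest non-zero component of $\psi$. Then $f=O(z^{n-k})$, so $f=0$ whenever $k<n-d$. The leading coefficient shows that $\Phi\psi_n$ has no component of degree less than $n-d$. That is, $\psi_n\in\cF_d$. Filtering $\cH_{\la,\La}$ by the lowest degree of $\psi$, we obtain $\dim\cH_{\la,\La}\leq\dim\cF_d$. This is finite by Proposition~\ref{prop:F}. \qed

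\begin{remark}
Since $B_i-F_i$ does not raise degrees, $L(\la)=\Uk v_\la$. So the boundary states $\psi$ are determined recursively by finite data, namely the module $\cH_{\la,\La}$ and the vector $\mathrm{ev}_\La(v_\la)$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:2}}\label{ss:pf2}
Suppose that $\La\in\Sigma_\la$ is not isolated. Then there is an orthonormal sequence in one eigenspace of $N_\bK$ whose spectral supports shrink to $\La$. It defines a joint eigenvector of the $T^\infty(z)$ in $\cK_\la$ with eigenvalue $\La$. By \eqref{eq:factor},
\begin{equation}\label{eq:hvz}
\La(z)=\La_1(z)\,\ft(z)/\ft(z^{-1})
\end{equation}
for some $\La_1\in\Sigma_\mu$ and some particle factor $\ft$. By Theorem~\ref{thm:inf},
\[
\nu(\La)\geq\nu(\La_1)+2,\qquad \cE(\La)=\cE(\La_1)-\ft'(1)\geq\cE(\La_1)+m.
\]
If $\La_1$ is not isolated in $\Sigma_\mu$, we repeat the step. The process stops because $\nu$ is bounded below.

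The product $\ft$ of the particle factors is unimodular on both circles. By reflection, it is meromorphic on $\C^\times$ and invariant under $z\mapsto q^2z$. If $a_j$ are its zeros in the annulus, its zeros and poles are $a_jq^{2\Z}$ and $\ol{a_j}^{\,-1}q^{2\Z}$. This gives the product formula. \qed

\subsection{Proof of Theorem~\ref{thm:1}}
Part (a) is contained in Theorem~\ref{thm:T}. Let $c<E_0+m$. The set $\{\La\in\Sigma_\la:\cE(\La)\leq c\}$ is compact, and its points are isolated by \eqref{eq:hvz}. So it is finite. Each of its points is an atom of the spectral measure. By Theorem~\ref{thm:3}, the corresponding eigenspace is a finite-dimensional $\Uk$-module, and its vectors satisfy \eqref{eq:bs}. This proves (b).

For (c), let $\chi$ be a ground state and put $H_n=h_0+\dots+h_n$. Then $\chi$ minimizes $H_n$ among the states that agree with it outside $[1,n]$ \cite[Thm.~6.2.52]{BR97}. Fix a unit vector $u\in\Dom H$. Comparing $\chi$ with the state obtained by substituting $u$ on $[1,n]$, we get $\chi(H_n)\leq\ip{u,H_nu}+2\|h\|$.

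Let $\chi_n$ be the product of $\chi$ on $[1,n]$ with the vector state of $u$ on the remaining sites. It has the form $\sum_j\ip{A_ju,\cdot\,A_ju}$ with $A_j\in\cA_{[1,n]}$ and $\sum_jA_j^*A_j=1$. Since $[H,A_j]=[H_n,A_j]$,
\[
\chi_n(H)=\ip{u,Hu}+\chi_n(H_n)-\ip{u,H_nu}\leq\ip{u,Hu}+4\|h\|.
\]
By Theorem~\ref{thm:T}(d) and (e), $\chi_n(N)$ is bounded. As $\chi_n\to\chi$ in the weak$^*$ topology, Theorem~\ref{thm:spin}(d) shows that $\chi$ is given by a density matrix on $\cH$. \qed

\end{document}
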